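# Stepwise converging neck expansions and finiteness for minimal submanifolds of analytic manifolds

Claude

*Autonomous unpublished manuscript*

**Abstract.** In a real analytic Riemannian manifold, Simon's Łojasiewicz inequality prevents the volumes of closed minimal submanifolds from accumulating along a smoothly convergent sequence. It gives no information when necks pinch. We study such degenerations by a method designed for domains with small self-similar holes. Each neck contributes two scales, $\varepsilon$ and $\varepsilon\log\varepsilon$. The minimal submanifolds near a degenerate limit are the zeros of finitely many series in these scales, which converge when their terms are grouped into packets. We prove that such a zero set cannot split into infinitely many components at the limit. It follows that, in every dimension and codimension, the closed minimal submanifolds with bounded volume and total curvature form finitely many deformation classes and have finitely many volumes. This applies to embedded hypersurfaces of bounded volume and index in ambient dimensions 3 to 7, and to immersed surfaces of bounded area and genus. No non-degeneracy is assumed.

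**Contents.** Introduction · 1. Model problem on a neck · 2. From a degenerating sequence to a finite system of equations · 3. Zero sets of stepwise convergent series · 4. The finiteness theorem · Appendices A and B

## Introduction

Compactness theorems describe how closed minimal submanifolds degenerate under bounds on their volume and on their total curvature or Morse index. For surfaces the theory goes back to Choi and Schoen [9], Anderson [2] and White [28]. For hypersurfaces it is due to Sharp [23], Chodosh, Ketover and Maximo [8], and Buzano and Sharp [6]. Curvature concentrates at finitely many points, where small pieces are attached through thin necks. This leads to finiteness of topological types and, for generic metrics, to finiteness theorems such as [7]. For a given metric it does not tell how many families of minimal submanifolds there are, or whether their volumes can accumulate.

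For analytic metrics, Simon [24] excludes accumulation along smoothly convergent sequences. The difficulty is bubbling. For branched two-spheres, discreteness of the areas is a conjecture of Simon and Lin [17]. Rupflin [22] excludes the lowest possible accumulation point in three-manifolds under non-degeneracy and transversality assumptions. Related results near special bubbling configurations are in [18, 21, 27]. They rest on identifying a dominant interaction term, and in general no such term is known.

Another approach comes from singularly perturbed boundary value problems. Lanza de Cristoforis [16] writes the problem in a domain with a small hole as a system for a slow and a fast unknown, which depends analytically on the size of the hole and decouples in the limit. Costabel, Dalla Riva, Dauge and Musolino [10] carry this to holes collapsing at a corner; see also [11]. There the exponents resonate, and the expansion converges only "stepwise", after suitable terms have been grouped.

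We apply these two ideas to the necks of minimal submanifolds. A convergent expansion determines the solutions exactly, so that no dominant term has to be found.

### 0.1. Geometric setting

Let $(X,g)$ be a closed real analytic Riemannian manifold of dimension $n+n'$, with $n\ge2$ and $n'\ge1$. For $K>0$, let $\mathcal M_K$ be the set of minimal immersions $F:M\to X$ of closed $n$-manifolds such that
$$\operatorname{Vol}(F)+\int_M|\mathrm{II}|^n\le K,\tag{0.1}$$
where $\mathrm{II}$ is the second fundamental form. The manifold $M$ is not fixed and need not be orientable.

Two minimal immersions are *deformation equivalent* if, up to a diffeomorphism of the domains, they are joined by a piecewise $C^1$ path in $C^1(M,X)$ consisting of stationary immersions. Such immersions are smooth and minimal after reparametrization. By the first variation formula, the volume is constant on each deformation class.

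### 0.2. Volumes and deformation classes

Our main result is Theorem 4.1:

> *The set $\mathcal M_K$ meets only finitely many deformation classes. In particular its elements have only finitely many volumes.*

Corollaries 4.3 and 4.4 give the same conclusion for hypersurfaces of bounded volume and index, and for surfaces of bounded area and genus. To our knowledge, neither statement was known for general analytic metrics. Analyticity cannot be dropped (Remark 4.5). We do not treat branched immersions, and the proof gives no effective bound.

### 0.3. Finiteness analysis

The proof has four steps, one in each section.

**Step 1.** We solve the minimal surface system on a neck whose length is proportional to a complex parameter $T$. The indicial roots are rational, so resonances produce powers of $T$ besides the powers of $e^{-T}$. We do not claim that the resulting double series converges. It does converge geometrically when arranged in packets.

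**Step 2.** We cut a degenerating sequence into necks and thick parts and match their Cauchy data, as in the gluing method of Mazzeo and Pacard [19]. The system decouples at $T=\infty$. It reduces to finitely many equations $G(a,T_1,\dots,T_J)=0$ given by stepwise convergent series.

**Step 3.** We show that infinitely many terms of any sequence of zeros tending to $(0,\infty)$ lie in one connected set of zeros. This is the central step, since the $T_j$ may grow at unrelated rates. It borrows several ideas:

- quasianalyticity through the Phragmén–Lindelöf principle, from Ilyashenko [14];
- sums of functions on shrinking discs, from Tougeron [26] and van den Dries and Speissegger [13];
- elimination by Weierstrass preparation, from Denef and van den Dries [12];
- regular subsystems, from Wilkie [29].

Related finiteness results for planar vector fields are [15], which excludes resonances, and [20]. We do not use them.

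**Step 4.** Connected sets of zeros give deformations, and the theorem follows.

## 1. Model problem on a neck

We introduce the class of series used throughout the paper and show that the Cauchy data of a minimal neck belong to it. For the first terms of a comparable expansion for harmonic maps, see Yin [30].

### 1.1. Packets

**Notation 1.1.** For $0<\delta\le\frac12$ let
$$\Omega_\delta=\{T\in\mathbb C:\ \operatorname{Re}T>1/\delta,\ |\operatorname{Im}T|<e^{\delta\operatorname{Re}T}\}.$$
Let $U$ be open in a complex Banach space. A *packet of order $d$* is a bounded holomorphic Banach-valued function on $U\times\Omega_\delta^J$ with the following property. For each $j$, the other variables being fixed, its values at the points $T_j+2\pi ik\in\Omega_\delta$, $k\in\mathbb Z$, are those of a polynomial in $k$ of degree at most $d$.

A series $\sum_{d\ge0}f_d$ is *stepwise convergent* if $f_d$ is a packet of order at most $Cd$ and $\sup\|f_d\|\le Cq^d$, with $q<1$.

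Orders add under products. They do not increase under limits, or under differentiation on a smaller domain. The next lemma is proved in Appendix A. Any further variables enter it as parameters.

**Lemma 1.2.** *Let $f$ be a packet of order $d$ on $\Omega_\delta$ with $\|f\|\le1$. Set $\varrho_d=(C_\delta(d+1))^{-2/\delta}$, with $C_\delta$ large. Then $f(T)=f^\sharp(e^{-T},T)$ for $|e^{-T}|\le\varrho_d$, where $f^\sharp(x,y)$ is holomorphic in $x$, polynomial in $y$, and*
$$\|f^\sharp(x,y)\|\le4\quad\text{if }|x|\le\varrho,\ \ |y|\le\varrho^{-\delta/2},\ \ 0<\varrho\le\varrho_d.$$
*Moreover $f^\sharp(0,y)$ is a constant $f(\infty)$. For some $\delta'>0$ depending only on $\delta$,*
$$\|f(T)-f(\infty)\|\le8\varrho_d^{-1}|e^{-T}|^{1/2}\quad\text{on }\Omega_{\delta'}.\tag{1.1}$$

### 1.2. The neck equation

We work in normal coordinates at a point of $X$. All constants below are uniform in this point. A *frame* is a pair $\sigma=(p,B)$, with $p$ near $0$ and $B=g(p)^{-1/2}O$, where $O$ is orthogonal. Let $\theta:\Gamma\to S^{n-1}$ be a connected covering of degree $m\le m_0$; thus $m=1$ if $n\ge3$. A *neck* is a graph
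$$(t,\theta)\mapsto p+B\big(r\theta,\,r\varphi(t,\theta)\big),\qquad r=\rho e^{t-\ell},\quad-\ell\le t\le\ell,\tag{1.2}$$
with $\varphi$ taking values in $\mathbb R^{n'}$. Solved for $\varphi_{tt}$, the minimal surface system reads
$$\varphi_{tt}+n\varphi_t+(n-1)\varphi+\Delta_\Gamma\varphi=Q.$$
Here $Q$ is analytic in $\sigma,r,\varphi,\varphi_t,\nabla\varphi$ and affine in $\nabla\varphi_t,\nabla^2\varphi$. Its Taylor coefficients are polynomial in $\theta$, so they preserve finite sums of eigenfunctions of $\Delta_\Gamma$. At $r=0$ it is the Euclidean nonlinearity. This has no constant or linear part, and it vanishes on planes, that is, when $\varphi$ is linear in $\theta$ and $\varphi_t=0$.

Put $\Phi=(\varphi,\varphi_t)$ and $\mathcal Q=(0,Q)$, and write the system as $\Phi_t=L\Phi+\mathcal Q$. We use the spaces $E^s=H^{s+1}(\Gamma)\times H^s(\Gamma)$ and fix an integer $s>n$.

The eigenvalues of $-\Delta_\Gamma$ are $j(j+n-2)$, with $j\in\frac1m\mathbb N$. On the $j$-th mode, $L$ has the eigenvalues $j-1$ and $1-n-j$. They coincide only for $n=2$, $j=0$. The kernel of $L$ consists of the planes.

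Let $P_-,P_0,P_+$ be the spectral projections for the negative, zero and positive eigenvalues. They are bounded on every $E^s$. For some $c_0>0$, on the $j$-th mode,
$$\|e^{zL}P_\mp\|\le C(1+|z|)e^{-c_0(1+j)|\operatorname{Re}z|}\qquad(\pm\operatorname{Re}z\ge0).\tag{1.3}$$
Since $H^s$ is an algebra, the properties of $Q$ give, for small $\|\Phi\|_{E^s}+|r|$,
$$\|\mathcal Q\|_{E^s}\le C\big(\|\Phi\|_{E^s}+|r|\big)\|(1-P_0)\Phi\|_{E^{s+1}}+C|r|.\tag{1.4}$$

### 1.3. Necks of complex length

Fix a multiple $\kappa$ of $m_0!$ with $\kappa\ge\max(4,4/c_0)$. Let $\ell=\kappa T$ with $T\in\Omega_{1/2}$. We join $-\ell$ to $\ell$ by the path
$$t(\tau)=\tau+i\,(\operatorname{Im}\ell)\max(-1,\min(\tau,1)),\qquad|\tau|\le\operatorname{Re}\ell.$$
For $\chi=(\chi_-,\chi_+)$ with $\chi_\pm\in P_\pm E^{s+1/2}$, we consider on this path the equation
$$\begin{aligned}\Phi(t)={}&e^{(t+\ell)L}\chi_-+e^{(t-\ell)L}\chi_++\int_0^tP_0\mathcal Q\,dt'\\&+\int_{-\ell}^te^{(t-t')L}P_-\mathcal Q\,dt'-\int_t^\ell e^{(t-t')L}P_+\mathcal Q\,dt'.\end{aligned}\tag{1.5}$$
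For real $T$, it describes the minimal necks with $P_\pm\Phi(\pm\ell)=\chi_\pm$ and $P_0\Phi(0)=0$. We use the weight and the norm
$$\mu(\tau)=e^{(|\tau|-\operatorname{Re}\ell)/\kappa},\qquad|||\Phi|||=\|\mu^{-1}\Phi\|_{C^0_\tau E^{s+1/2}}+\|\mu^{-1}\Phi\|_{L^2_\tau E^{s+1}}.$$

**Proposition 1.3.** *For every small $\varepsilon_0>0$ there is $\varepsilon_1>0$ such that the following holds for $\|\chi\|+|\rho|<\varepsilon_1$, $T\in\Omega_{1/2}$, and $\sigma$ in a complex neighbourhood of the frames at $0$.*

1. *Equation (1.5) has a unique solution with $|||\Phi|||<\varepsilon_0$.*
2. *Its Cauchy data $\mathcal N^\pm=\Phi(\pm\ell)\in E^{s+1/2}$ are sums $\sum_{d\ge1}\mathcal N^\pm_d$ of packets of order $4d$ bounded by $C2^{-d}$.*
3. *The $\chi$-derivative of their limit at $T=\infty$ differs from $\chi\mapsto\chi_\pm$ by at most $C\varepsilon_0$ in norm.*

*Proof.* Write $D=|\tau-\tau'|$. We have $\mu(\tau')\le e^{D/\kappa}\mu(\tau)$, and
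$$\big(1+|t(\tau)-t(\tau')|\big)\,|\dot t(\tau')|\,\mu(\tau')\le C(1+D)e^{D/\kappa}.$$
The second inequality is clear if the segment $[\tau',\tau]$ avoids $[-1,1]$. Otherwise it follows from $\mu(\tau')\le C\mu(0)e^{D/\kappa}$ and $(1+|\operatorname{Im}\ell|)^2\mu(0)\le C$.

Consider the last two integrals in (1.5) as maps from $\mu^{-2}\mathcal Q$ to $\mu^{-1}\Phi$. By (1.3), their kernels on the $j$-th mode are bounded by $Ce^{-c_0(1+j)D/4}$. By Young's inequality their norms are $O((1+j)^{-1})$ from $L^2$ to $L^2$, and $O((1+j)^{-1/2})$ from $L^2$ to $L^\infty$. The integral of $P_0\mathcal Q$ has finite rank in $\theta$ and kernel bounded by $Ce^{-D/\kappa}$. The first two terms of (1.5) are estimated in the same way. Summing over the modes, we bound the norm of the right hand side by
$$C\|\chi\|+C\|\mu^{-2}\mathcal Q\|_{L^2E^s}.$$

Since $|r|\le|\rho|\mu^\kappa$, (1.4) gives $\|\mu^{-2}\mathcal Q\|_{L^2E^s}\le C(|||\Phi|||^2+|\rho|)$. Take $2\varepsilon_1=\varepsilon_0^2$. By Cauchy's estimate, the integral terms have Lipschitz constant $C\varepsilon_0$ on the ball $|||\Phi|||\le\varepsilon_0$. So (1.5) is a contraction for $\|\chi\|+|\rho|<2\varepsilon_1$, uniformly in $T$. This proves (1), and the solution is holomorphic in $(\sigma,\chi,\rho)$.

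Let $\Phi_d$ be its homogeneous part of degree $d$ in $(\chi,\rho)$. Then $|||\Phi_d|||\le C2^{-d}$ on the ball of radius $\varepsilon_1$. Suppose first that $\chi$ involves finitely many modes. By induction, $\Phi_d$ is a finite sum of eigenfunctions multiplied by terms
$$e^{kt/m}e^{k'T}t^\alpha T^{\alpha'},\qquad k,k'\in\mathbb Z,\quad\alpha+\alpha'\le4d-2.$$
Indeed, for $d\ge2$ the source is a sum of products of at least two factors, each equal to $r$ or to an earlier term, and the integrals raise the polynomial degree by at most two. Hence $\Phi_d(\pm\ell)$ is a packet of order $4d$. By density and the uniform bounds, this remains true for every $\chi$. This proves (2).

The limit at $T=\infty$ exists by (1.1). Statement (3) follows from the Lipschitz bound, because $e^{2\ell L}P_-$ and $e^{-2\ell L}P_+$ tend to zero. ∎

### 1.4. Flat annuli

Call a minimal annulus around $p$ *$\varepsilon$-flat between $r_-$ and $r_+$* if the following holds for each $r\in[r_-,r_+]$. Its part at distance between $r/4$ and $4r$ from $p$, dilated by $1/r$, is a graph of $C^{s+3}$ norm at most $\varepsilon$ over an $m$-fold covered $n$-plane through $p$. The plane may depend on $r$. The next statement is a decay estimate of the type of Allard and Almgren [1].

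**Proposition 1.4.** *Let $\varepsilon$ and $\rho=r_+$ be small, and let $2\ell=\log(r_+/r_-)$ be large. In a suitable frame at $p$, an $\varepsilon$-flat annulus is a neck (1.2) that solves (1.5), and $|||\Phi|||\le C(\varepsilon+\rho)$.*

*Proof.* Start from the plane at the middle scale. Tilting it by a small linear map $A$ changes $P_0\Phi(0)$ by $-A+O(\varepsilon|A|+|A|^2)$. So a tilt of size $O(\varepsilon)$ achieves $P_0\Phi(0)=0$.

Fix a small $\varepsilon_2$, independent of $\varepsilon$ and $\rho$. Let $I\subset[-\ell,\ell]$ be the largest interval around $0$ on which the annulus is a graph with $\|\Phi\|_{E^s}\le\varepsilon_2$. Put $\Psi=(1-P_0)\Phi$. By flatness, $\|\Psi\|_{E^{s+1}}\le C\varepsilon$ on $I$.

Represent $\Psi$ as in (1.5), from the two ends of $I$, and use the norm with weight $\mu_I=\exp(-\operatorname{dist}(t,\partial I)/\kappa)$. Young's inequality and (1.4) give
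$$|||\Psi|||_I\le C\varepsilon+C(\varepsilon_2+\rho)|||\Psi|||_I+C\rho.$$
Hence $|||\Psi|||_I$ and $\|\mu_I^{-1}\mathcal Q\|_{L^2E^s}$ are $O(\varepsilon+\rho)$. So is $P_0\Phi=\int_0^tP_0\mathcal Q$, because $\mu_I$ is bounded in $L^2$.

Therefore $\|\Phi\|_{E^s}<\varepsilon_2/2$ on $I$, which forces $I=[-\ell,\ell]$ and $\mu_I=\mu$. The integral formula now gives $|||P_0\Phi|||\le C(\varepsilon+\rho)$ as well. ∎

## 2. From a degenerating sequence to a finite system of equations

In this section $F_k:M_k\to X$ is a sequence in $\mathcal M_K$, and we pass to subsequences freely. We use two standard facts.

The first is the monotonicity formula. For small $r$, the ratio $\Theta(r)=e^{Cr}r^{-n}\operatorname{Vol}F_k^{-1}(B_r(p))$ is nondecreasing and bounded in terms of $K$ and $g$. Blow-up limits on which it is constant are cones.

The second is that proper minimal immersions with locally bounded volume and second fundamental form subconverge smoothly, up to reparametrization, to a minimal immersion. This follows from [5] and elliptic regularity.

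### 2.1. Choice of the scales

We shall index the scales by a rooted tree. Each vertex $v$ other than the root has a centre $p_v=p_{v,k}$ and a scale $\lambda_v=\lambda_{v,k}\to0$. We use normal coordinates $y$ at $\lim p_{v,k}$ and set $Y_v=(y-p_v)/\lambda_v$. The root stands for $X$ itself; in each of these charts we give it centre $0$ and scale $1$.

**Lemma 2.1.** *There is $m_0=m_0(K,g)$ such that, for any $\varepsilon>0$, a finite tree can be chosen with the following properties. Here $w$ denotes the parent of $v$.*

1. *$\lambda_v/\lambda_w\to0$, and $q_v=(p_v-p_w)/\lambda_w$ converges. Different children of $w$ give different limit points.*
2. *In the coordinates $Y_w$, the second fundamental forms are locally bounded away from these limit points.*
3. *If $R$ is large, and then $k$ is large, the part of $F_k$ between the distances $R\lambda_v/4$ and $4\lambda_w/R$ from $p_v$ consists of at most $m_0$ annuli. They are $\varepsilon$-flat and have degree at most $m_0$.*

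*Proof.* We first find finitely many sequences $p^i_k$ and $\lambda^i_k\to0$ such that
$$|\mathrm{II}_k|\le\frac C{d_k\circ F_k},\qquad d_k=\min\big\{1,\ \min_i(\operatorname{dist}(\cdot,p_k^i)+\lambda_k^i)\big\}.\tag{2.1}$$
Suppose this fails for the sequences chosen so far. Take a maximum point of $|\mathrm{II}_k|\,d_k\circ F_k$. Let $p_k$ be its image and $1/\lambda_k$ the value of $|\mathrm{II}_k|$ there.

Then $\lambda_k=o(d_k(p_k))$, and $|\mathrm{II}_k|\le2/\lambda_k$ over the ball of radius $d_k(p_k)/2$ around $p_k$. By elliptic estimates, $|\mathrm{II}_k|\ge1/(2\lambda_k)$ on an intrinsic ball of radius $c\lambda_k$. This ball carries a definite amount of total curvature. It is disjoint from each ball found earlier, because either it is far from it or $\lambda_k/\lambda^i_k\to0$. By (0.1) the process stops.

Add to each $p^i_k$ a companion point at distance $\lambda^i_k$. We may assume that all these points converge, and that all ratios of their distances converge in $[0,\infty]$. The children of the root are the maximal sets of points with a common limit in $X$. For such a set $v$, let $p_v$ be one of its points and $\lambda_v$ its diameter. Its children are its maximal subsets of at least two points with a common limit in the coordinates $Y_v$, and so on.

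Then (1) holds. Estimate (2.1) gives (2), and also $|\mathrm{II}_k|\le C/\operatorname{dist}(\cdot,p_v)$ in the region between $v$ and its parent.

In this region, call a radius $r$ *good* if both the total curvature in $B_{16r}\setminus B_{r/16}$ and $\Theta(16r)-\Theta(r/16)$ are less than $\varepsilon'$. If $\varepsilon'$ and $r$ are small, the submanifold is $\varepsilon$-flat at every good radius. Otherwise a blow-up would give a contradiction, since its limit is a totally geodesic cone, hence a union of covered planes through the origin. Their number and degrees are bounded by the bound for $\Theta$.

The radii that are not good are covered by a bounded number of intervals $[r,2r]$. Along a subsequence, each of these is comparable to $\lambda_v$, to $\lambda_w$, or to one of finitely many intermediate scales. We insert the intermediate scales as new vertices with centre $p_v$. This preserves (1) and (2) and gives (3). ∎

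### 2.2. The matching problem

We choose $\varepsilon_0$ small, then $\varepsilon_1$ as in Proposition 1.3, then $\varepsilon\ll\varepsilon_1$, and finally $R\gg1/\varepsilon_1$.

By Proposition 1.4, each annulus $e$ between $v$ and its parent $w$ contains a neck with centre $p_v$, frame $B_e=g(p_v)^{-1/2}O_e$, outer radius $\rho=\lambda_w/R$ and inner radius $R\lambda_v$. Its half-length is $\kappa T_v$, where
$$\lambda_v=R^{-2}\eta_v\lambda_w,\qquad p_v=p_w+\lambda_wq_v,\qquad\eta_v=e^{-2\kappa T_v}.\tag{2.2}$$
Along the sequence $T_v\to\infty$, and we may assume that the $O_e$ converge.

Remove the necks. The remaining pieces, each in its own coordinates $Y_v$, converge smoothly to minimal immersions of compact manifolds with boundary $\Sigma_v$. Near the two ends of the neck $e$ they are graphs
$$Y_w=q_v+B_e(x,U(x)),\quad\tfrac1R\le|x|\le\tfrac2R;\qquad\quad Y_v=B_e(x,U(x)),\quad\tfrac R2\le|x|\le R.\tag{2.3}$$
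Here $x$ ranges over a covered annulus, and $\varphi=U/|x|$. We may assume that the identifications of these boundaries with the ends of the necks do not depend on $k$.

We now treat $z=(q_v,\eta_v,O_e)$ as a free finite-dimensional parameter near its limit $z_\infty$. The first two formulas of (2.2) define $p_v$ and $\lambda_v$. The third will be imposed at the end. The rescaled metrics $g(p_v+\lambda_vY)$ are analytic in $z$, also at $\eta_v=0$.

Along $\Sigma_v$, choose a bundle complementary to the tangent bundle and equal to $B_e(0\times\mathbb R^{n'})$ on the collars. For a small section $u$, define an immersion $F_v(z,u)$ as follows. Near the boundary use (2.3) with $U=U_\infty+u$, where $U_\infty$ describes the limit. In the interior use the exponential map along the limit. Join the two formulas by a cutoff in the chart.

Let $H_v(z,u)$ be the Euler–Lagrange operator of the volume with respect to $u$. It is an analytic map from a neighbourhood of $(z_\infty,0)$, with $u\in H^{s+2}(\Sigma_v)$, into $H^s(\Sigma_v)$. It vanishes exactly when $F_v(z,u)$ is minimal.

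Let $\operatorname{tr}^\pm_eu\in E^{s+1/2}$ be the Cauchy data $(\varphi,\varphi_t)$ of the graphs (2.3) at the outer and inner end of $e$. The matching problem is
$$H_v(z,u_v)=0,\qquad\operatorname{tr}_e^\pm u=\mathcal N^\pm_e(z,\chi_e,T_v).\tag{2.4}$$

By smooth convergence and Propositions 1.3 and 1.4, $F_k$ gives for large $k$ a solution of (2.4). Moreover $(z_k,u_k,\chi_k)\to(z_\infty,0,\chi_\infty)$, with $\|\chi_\infty\|\ll\varepsilon_1$.

Conversely, take a real solution near this limit with $\eta_v=e^{-2\kappa T_v}$. Its pieces fit together to a $C^1$ immersion of a fixed closed manifold. The boundary terms in the first variation cancel, so the immersion is stationary. We parametrize the necks over a fixed interval, by maps that are translations near the ends. The immersion then depends in a $C^1$ way on $(z,u,\chi,T)$.

Set $\mathsf w=(z-z_\infty,u,\chi-\chi_\infty)$. By Proposition 1.3 and (1.1), we can write (2.4) as
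$$\mathsf F(\mathsf w)+\sum_{d\ge1}\mathsf R_d(\mathsf w,T)=0,\qquad\|\mathsf R_d\|\le C(d+1)^42^{-d}\max_v|e^{-T_v}|^{1/2}.\tag{2.5}$$
Here $\mathsf F$ is holomorphic and independent of $T$, and $\mathsf R_d$ is a packet of order $4d$. Passing to the limit along the sequence gives $\mathsf F(0)=0$.

**Lemma 2.2.** *The operator $D\mathsf F(0)$ is Fredholm.*

*Proof.* We may ignore $z$. Let $\mathsf J$ be the linearization of the $H_v$ in $u$. The Dirichlet problem for $\mathsf J$ is Fredholm. On the collars, up to an invertible factor, its principal part is scalar and differs from the Laplacian by $O(\varepsilon+1/R)$.

Let $\mathsf D=(1-\Delta_\Gamma)^{1/2}$. The Dirichlet-to-Neumann operator of $\mathsf J$ is pseudodifferential, and its principal symbol is determined by that of $\mathsf J$ [25, Ch. 7]. So at the end $\pm$ of a neck, the linearized Cauchy data of the thick part are $(f,\mp\mathsf Df)$, where $f$ is the Dirichlet trace. This holds up to a bounded function of $\mathsf Ju$, a compact operator, and an operator of norm $O(\varepsilon+1/R)$.

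Up to finite-dimensional spaces and compact operators, the range of $P_\pm$ consists of the pairs $(f',\pm\mathsf Df')$. By Proposition 1.3(3), the question reduces to a compact perturbation of an operator within $O(\varepsilon_0)$ of the direct sum of the maps
$$(f,f')\mapsto\big(f-f',\,\mp\mathsf D(f+f')\big).$$
These are isomorphisms whose inverses are bounded in terms of $\Gamma$ and $s$ alone. ∎

### 2.3. Reduction to finite dimensions

**Proposition 2.3.** *There are finitely many stepwise convergent series $G_i(a,T)$ on $\{a\in\mathbb C^I:|a|<\delta\}\times\Omega_\delta^J$, real at real points, with the following properties.*

1. *Each real common zero defines a stationary immersion $F_{a,T}$ of a fixed closed manifold, and $C^1$ paths of zeros give $C^1$ paths of immersions.*
2. *Along a subsequence, $F_k$ is a reparametrization of $F_{a_k,T_k}$, where $a_k\to0$ and all components of $T_k$ tend to $+\infty$.*

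*Proof.* Write $\mathsf w=a+\mathsf w'$, with $a$ in the kernel of $D\mathsf F(0)$ and $\mathsf w'$ in a closed complement. Let $\Pi$ be a real projection onto the range. For $|\zeta|<3/2$ consider
$$\Pi\Big(\mathsf F(a+\mathsf w')+\sum_{d\ge1}\zeta^d\,\mathsf R_d(a+\mathsf w',T)\Big)=0.$$
By (2.5), the sum is uniformly small when $\delta$ is small. The contraction principle gives a unique small solution $\mathsf w'=\sum_d\zeta^d\mathsf w'_d(a,T)$. It is holomorphic and bounded, so $\|\mathsf w'_d\|\le C(2/3)^d$.

The term $\mathsf w'_0$ does not depend on $T$. For $d\ge1$, the term $\mathsf w'_d$ is obtained by applying a $T$-independent operator to a finite sum of expressions
$$D^l\mathsf F(a+\mathsf w'_0)[\mathsf w'_{d_1},\dots,\mathsf w'_{d_l}],\qquad D^l\mathsf R_{d_0}(a+\mathsf w'_0,T)[\mathsf w'_{d_1},\dots,\mathsf w'_{d_l}],$$
in which the indices $d_i$ add up to $d$ and only earlier terms $\mathsf w'_{d_i}$ occur. By induction, $\mathsf w'_d$ is a packet of order $4d$.

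The same argument applies to the finitely many components of the equation that $\Pi$ discards. At $\zeta=1$ we take for the $G_i$ these components, together with the functions $\eta_v(a,T)-e^{-2\kappa T_v}$. Statements (1) and (2) follow from Section 2.2 and the uniqueness of $\mathsf w'$. ∎

## 3. Zero sets of stepwise convergent series

This section uses only Section 1.1, and its notation is independent of the geometry. We argue by induction on the number of variables $T_j$. The exponentials of the largest $T_j$ are treated as independent small quantities, with coefficients in a ring that has fewer such variables.

### 3.1. Points, curves and the statement

Let $\mathcal A_0$ be the algebra of germs, as $\delta\to0$, of stepwise convergent series on $\{|a|<\delta\}\times\Omega_\delta^J$ that are real at real points. Set $\mathcal A=\mathcal A_0[e^{T_1},\dots,e^{T_J}]$. This algebra contains the $T_j$ and is stable under differentiation.

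We handle sequences through an ultrapower ${}^*\mathbb R$ of $\mathbb R$ along a free ultrafilter on $\mathbb N$. A *point* is an element $P=(a,T)$ of ${}^*\mathbb R^{I+J}$ with $a$ infinitesimal and every $T_j$ positive infinite. For a set $C\subset\mathbb R^{I+J}$, the relation $P\in{}^*C$ means that the indices of the terms lying in $C$ form a member of the ultrafilter.

A *half-strip* is a set $\{\operatorname{Re}\tau>1/\delta,\ |\operatorname{Im}\tau|<\delta\}$.

**Definition 3.1.** A *strip field* is a real closed field $\mathcal H\supset\mathbb R$ of germs at $+\infty$ of functions of $\tau$, stable under $d/d\tau$, such that each nonzero $f\in\mathcal H$ extends holomorphically and without zeros to a half-strip on which $f'/f$ is bounded.

Such an $f$ has a limit in $[-\infty,\infty]$ and satisfies $e^{-C\tau}\le|f|\le e^{C\tau}$. On a sufficiently narrow half-strip, $f(\tau)/f(\operatorname{Re}\tau)$ is as close to $1$ as we wish. The convergent real Puiseux series in $e^{-\tau}$ form a strip field $\mathcal H_{\rm P}$.

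**Theorem 3.2.** *Let $P$ be a point.*

(i) *Let $\mathcal F\subset\mathcal A$ be finite. There is a connected set $C\subset\mathbb R^{I+J}$, with $P\in{}^*C$, on which each $f\in\mathcal F$ is defined and has the same sign ($-$, $0$ or $+$) as at $P$. Moreover there are a strip field $\mathcal H$ and a curve $\gamma(\tau)$ in $C$ tending to $(0,\infty)$ such that:*

- *$f\circ\gamma\in\mathcal H$ for all $f\in\mathcal A$, and $f\circ\gamma=0$ whenever $f(P)=0$;*
- *$\tau=O(\max_jT_j\circ\gamma)$ if $J\ge1$, and $\mathcal H=\mathcal H_{\rm P}$ if $J=0$.*

(ii) *Let $\mathcal O$ be a convex subring of ${}^*\mathbb R$ containing $\mathbb R$ and the numbers $e^{T_j}$, and let $\mathfrak m$ be its maximal ideal. There is a point $P^0\equiv P$ modulo $\mathfrak m$ at which every element of $\mathcal A$ is zero or a unit of $\mathcal O$.*

In (ii), $f(P)=0$ implies $f(P^0)=0$, since the derivatives of $f$ are bounded in $\mathcal O$.

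Only the first assertion of (i) is needed later. The others carry the induction. We assume $J\ge1$ and that the theorem holds for smaller $J$ and all $I$. The case $J=0$ is treated at the end.

### 3.2. Separation of the largest scale

Suppose that $S=T_1$ is the largest of the $T_j$. Call a number *low* if its quotient by $S$ is infinitesimal. Choose among the $T_j$ a basis $\mathbf S=(S_1,\dots,S_r)$, with $S_1=S$, of their $\mathbb Q$-span modulo low numbers. Then $S_i/S$ differs by an infinitesimal from a real number $\omega_i>0$, and the $\omega_i$ are linearly independent over $\mathbb Q$. For $\alpha\in\mathbb Q^r$ set
$$x^\alpha=e^{-\alpha\cdot\mathbf S},\qquad v(\alpha)=\alpha\cdot\omega.$$

Each $T_j$ that is not low equals $\alpha_j\cdot\mathbf S+L_j$, with $v(\alpha_j)>0$ and $L_j$ low. Either $L_j$ is a real constant plus an infinitesimal, or it is infinite. We form a new point $b=(a^\flat,T^\flat)$ as follows.

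- $T^\flat$ consists of the low $T_j$ and of the infinite $|L_j|$. It has at most $J-r$ components.
- $a^\flat$ consists of $a$, of $1/S$, of the infinitesimals just mentioned, and of the quotient $S^{-1}\sum_jT_j^\flat$.

Then $P=\pi(b)$, where $\pi$ is a polynomial in $b$ and $S$. Let $\mathcal A^\flat$ be the algebra in the variables $b$, and put $\Lambda=S\exp\sum_jT^\flat_j$.

Let $\mathcal O^\flat$ be the ring of numbers bounded by a power of $\Lambda(b)$, and $\mathfrak m^\flat$ its maximal ideal. Part (ii) gives a point $b^0\equiv b$ at which every element of $\mathcal A^\flat$ is zero or a unit of $\mathcal O^\flat$. Thus
$$P=\pi(b^0)+h_P,\qquad h_P\in(\mathfrak m^\flat)^{I+J}.\tag{3.1}$$
From now on $b$ denotes a variable.

Let $\mathfrak p\subset\mathcal A^\flat$ be the ideal of functions vanishing at $b^0$. It contains the relation that defines the last component of $a^\flat$. Choose $f_1,\dots,f_k\in\mathfrak p$, with $k$ maximal, such that a $k\times k$ minor $D_0$ of their Jacobian matrix is not in $\mathfrak p$. Let $Z$ be the complex manifold $\{f_1=\dots=f_k=0,\ D_0\ne0\}$.

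Bordering this minor defines vector fields with coefficients in $\mathcal A^\flat$ that span the tangent bundle of $Z$. By the maximality of $k$, they map $\mathfrak p$ into itself.

A *set of denominators* is a finite set $\mathcal D\subset\mathcal A^\flat[S]$ that contains some $\Lambda^\nu D_0$ and whose elements satisfy $|D(b^0)|>2$. Any function that does not vanish at $b^0$ can be put into $\mathcal D$ after multiplication by a power of $\Lambda$.

Let $\Pi_\delta$ be the convex set defined by $|a^\flat|<\delta$, $\operatorname{Re}T^\flat_j>1/\delta$ and $|\operatorname{Im}T^\flat_j|<\delta\operatorname{Re}T_j^\flat$. Let $Z_\delta$ be the union of those components of
$$\{b\in Z\cap\Pi_\delta:\ |\operatorname{Im}S|<\delta\operatorname{Re}S,\ \ |D|>1\text{ for all }D\in\mathcal D\}\tag{3.2}$$
on which all elements of $\mathfrak p$ that are holomorphic on $\Pi_\delta$ vanish.

Apply part (i) to $b^0$, with a family that fixes the signs of the $f_i$, of $1/S$ and of $D^2-4$ for $D\in\mathcal D$. We call the resulting curve $\gamma$ *adapted* to $\mathcal D$.

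**Lemma 3.3.** *An adapted curve maps some half-strip into each $Z_\delta$, and $S/\tau\to\infty$ along it. For every $\delta$, the connected set in (i) can be chosen inside $Z_\delta$. In particular $b^0\in{}^*Z_\delta$.*

*Proof.* By the properties of strip fields, $\gamma$ maps a half-strip into one component of (3.2). For $f\in\mathfrak p$, all iterated derivatives of $f$ along the above vector fields lie in $\mathfrak p$, so they vanish on $\gamma$. If $f$ is holomorphic on $\Pi_\delta$, it therefore vanishes on that component.

If $T^\flat$ has components, then $\tau=O(\sum T_j^\flat)=o(S)$. If it has none, then $S$ is an unbounded element of $\mathcal H_{\rm P}$, so $S\ge e^{c\tau}$.

Finally, the real points of (3.2) are described by finitely many sign conditions. We add them to the family. The connected set then lies in the component that contains the end of $\gamma$. ∎

### 3.3. Gevrey functions

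We work over two kinds of base.

- **(A)** The domains are the $Z_\delta$. The coefficient ring is $\mathcal K=\mathcal A^\flat[S,1/\mathcal D]/(\mathfrak p)$, and the gauge is $|\Lambda|$. A coefficient is *defined* on $Z_\delta$ if it has a representative whose numerator is holomorphic on $\Pi_\delta$.
- **(B)** The domains are the half-strips of an adapted curve. The coefficient ring is $\mathcal K=\mathcal H$, and the gauge is $e^{\operatorname{Re}\tau}$.

In both cases we denote the gauge by $\Lambda$. As $\delta\to0$, we have $\log\Lambda=o(\operatorname{Re}S)$ and $S_i/S\to\omega_i$ uniformly. Each coefficient is bounded by a power of $\Lambda$ on a small domain. A coefficient that is zero in $\mathcal K$ vanishes on any domain where it is defined.

A *monomial basis* is a tuple $\xi=(x^{\beta_1},\dots,x^{\beta_r})$, where the $\beta_i$ form a basis of $\mathbb Q^r$ and $v(\beta_i)>0$. On small domains,
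$$e^{-C\operatorname{Re}S}\le|\xi_i|\le e^{-c\operatorname{Re}S}.$$
Finitely many $x^\alpha$ with $v(\alpha)\ge0$ are always monomials in one such basis. To see this, enclose the $\alpha$ in a simplicial cone with rational generators in $\{v>0\}$, and divide the generators by a suitable integer.

**Definition 3.4.** Let $f$ be holomorphic for $b$ in a domain and $h\in\mathbb C^l$, $|h|<\Lambda^{-\nu}$, and real at real points. We call $f$ *Gevrey*, with series
$$\hat f=\sum_{\alpha\in\mathbb N^r}c_\alpha(h)\xi^\alpha\in\mathcal K[[\xi,h]],$$
if all coefficients are defined on that domain, the $c_\alpha$ converge for $|h|<\Lambda^{-\nu}$, and for all $\alpha$ and all $N\ge1$
$$|c_\alpha|\le\big((1+|\alpha|)\Lambda\big)^{\nu(1+|\alpha|)},\qquad\Big|f-\sum_{|\alpha|<N}c_\alpha\xi^\alpha\Big|\le(N\Lambda)^{\nu N}|\xi|^N.\tag{3.3}$$

We may always decrease $\delta$ and increase $\nu$. With this convention, (3.3) is equivalent to the following condition, in which $\epsilon_N=(N\Lambda)^{-\nu}$.

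> **(∗)** For each $b$ and $N$ there is a holomorphic function $f_N(\zeta,h)$ on $|\zeta|<\epsilon_N$, $|h|<\Lambda^{-\nu}$, bounded by $\Lambda^\nu$, whose Taylor series agrees with $\hat f$ in all degrees less than $N$ in $\zeta$, and such that $|f-f_N(\xi,h)|\le\Lambda^\nu(|\xi|/\epsilon_N)^N$ if $|\xi|<\epsilon_N$.

Indeed, (3.3) implies (∗) with $f_N$ the truncated series. Conversely, Cauchy's estimates give the first bound in (3.3), and the Schwarz lemma gives the second when $|\xi|\le\epsilon_N/2$. For larger $|\xi|$, the second bound follows from the first and from $|f|\le2\Lambda^\nu$.

The link with stepwise convergence is the next lemma, proved in Appendix B.

**Lemma 3.5.** *For $f\in\mathcal A$, the function $f(\pi(b)+h)$ is the product of some $x^\alpha$ and a Gevrey function over the base* (A).

A *distinguished polynomial* is a monic polynomial in $h_l$ whose other coefficients are Gevrey functions of $h'=(h_1,\dots,h_{l-1})$ with series without constant term.

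**Lemma 3.6.**

1. *Gevrey functions are stable under sums, products, refinement of the monomial basis, and substitution for $h$ of Gevrey functions without constant term. They are stable under division by a monomial $\xi^\alpha$ that divides their series and, over* (B), *under $d/d\tau$.*
2. *Suppose that $\hat f(0,0,h_l)=c\,h_l^d+\cdots$ with $c$ invertible in $\mathcal K$. Then $f=uW$, where $W$ is distinguished of degree $d$, the functions $u$ and $1/u$ are Gevrey, and $|u/c-1|<\frac12$. Every Gevrey function is a Gevrey multiple of $W$ plus a polynomial in $h_l$ of degree less than $d$ with Gevrey coefficients.*
3. *If $\hat f=0$, then $|f|\le\exp(-e^{c\operatorname{Re}S})$ on a small domain, for some $c>0$.*

*Proof.* (1) For the first four operations, apply the operation to the functions $f_N$ in (∗). For a substitution, note that an approximant without constant term is smaller than any given power of $1/\Lambda$ once $\nu$ is increased.

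For the division, choose $N_0\ge|\alpha|$ with $|\xi^\alpha|\ge|\xi|^{N_0}$ and use (3.3) at order $N+N_0$. For the derivative, apply Cauchy's estimate to (3.3) on discs of radius $\Lambda^{-\nu'}$. If $\nu'$ is large, $\Lambda$ and $\xi$ change by bounded factors on these discs.

(2) By Cauchy's estimates there are $\nu_1\ll\nu_2$ with the following property. On the circle $|h_l|=\Lambda^{-\nu_1}$, both $f$ and all $f_N$ differ from $c\,h_l^d$ by less than half its modulus, provided that $|h'|<\Lambda^{-\nu_2}$ and $|\zeta|<\epsilon_N\Lambda^{-\nu_2}$.

The Weierstrass quotient of $g$ by $f$ is the Cauchy integral of $g/f$ over this circle, and the remainder is obtained by subtraction. The same formulas applied to $g_N$ and $f_N$ give approximants. Their bounds and Lipschitz constants are powers of $\Lambda$.

By uniqueness of formal division, these approximants agree in degrees less than $N$ with the formal quotient and remainder. The coefficients of the latter lie in the ring generated by $1/c$ and the coefficients of $\hat f$ and $\hat g$. So (∗) holds. Taking $g=h_l^d$ gives the factorization, and the case $d=0$ gives the inverse.

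(3) In (3.3), take for $N$ the integer part of $|\xi|^{-1/(2\nu)}/\Lambda$. ∎

Over the base (A), let $\mathcal R_l(\mathcal D)$ be the ring of products of some $x^\alpha$ and a Gevrey function of $l$ variables. Let $\mathcal R_l$ be the union over all $\mathcal D$. By Lemma 3.3, its elements can be evaluated at $(b^0,h)$ for every $h\in(\mathfrak m^\flat)^l$.

**Lemma 3.7.** *After enlarging $\mathcal D$ and making a real linear change of $h$, finitely many elements of $\mathcal R_l$ with nonzero series can be written as $x^\alpha uW$, with $u$ and $W$ as in Lemma 3.6(2). If $l=0$, then $W=1$. Over* (B), *with $l=0$, a nonzero series gives $f=c\,x^\alpha(1+o(1))$ on a half-strip, with $c\in\mathcal H\setminus\{0\}$.*

*Proof.* Let $\alpha_0$ be the exponent of least $v$ in the support of the series. By Dickson's lemma, the support is contained in finitely many translates of $\mathbb N^r$ based at its own elements. Hence, in a finer basis, $x^{\alpha_0}$ divides the series, and the quotient is a nonzero series in $h$ at $\xi=0$.

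A generic linear change makes these finitely many series nonzero on the $h_l$-axis. We put their first nonzero coefficients into $\mathcal D$ and apply Lemma 3.6. ∎

### 3.4. Quasianalyticity

We use the following form of the Phragmén–Lindelöf principle. A bounded holomorphic function on a half-strip that is $O(\exp(-e^{C\operatorname{Re}\tau}))$ for every $C$ vanishes identically.

**Lemma 3.8.** *Let $\gamma$ be adapted. Let $\mathcal H_1$ be the set of products of some $x^\alpha$ and a Gevrey function over* (B), *with $l=0$. An element of $\mathcal H_1$ with zero series is zero. With $S\circ\gamma$ as the new variable, $\mathcal H_1$ is a strip field.*

*Proof.* The first assertion follows from Lemma 3.6(3), since $S/\tau\to\infty$. By Lemma 3.7, $\mathcal H_1$ is then a field. The leading exponent defines a valuation with divisible value group $v(\mathbb Q^r)$ and real closed residue field $\mathcal H$. Lemma 3.6(2) with $d=1$ shows that it is henselian. Therefore $\mathcal H_1$ is real closed. It is stable under $d/dS=(S')^{-1}d/d\tau$.

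By l'Hôpital's rule, $S'\to+\infty$ and $S_i'/S'\to\omega_i$. On a narrow half-strip we have $\operatorname{Re}S'>|S'|/2$, so $S$ is injective there. Since $S'\to\infty$, the image of any such half-strip contains a half-strip in the variable $S$, on which $d\tau/dS$ and $dS_i/dS$ are bounded. The formula $f=c\,x^\alpha(1+o(1))$ and Cauchy's estimate now bound the logarithmic derivative of $f$ with respect to $S$. ∎

Restriction to a curve adapted to $\mathcal D$ takes Gevrey functions over (A) to Gevrey functions over (B). We can then substitute for $h$ any elements of $\mathcal H_1$ of positive valuation. This gives a homomorphism $\mathcal R_l(\mathcal D)\to\mathcal H_1$ that annihilates every element with zero series.

**Lemma 3.9.** *Let $f\in\mathcal R_l(\mathcal D)$ have zero series, and let $\delta$ be small. Then $f$ vanishes over every component of $Z_\delta$ that contains the end of an adapted curve. In particular $f(b^0,h)=0$ for all $h\in(\mathfrak m^\flat)^l$.*

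*Proof.* Along the curve, $D_0^{-1}$ and the first two derivatives of the $f_i$ are bounded by powers of $e^{\operatorname{Re}\tau}$, also at distances up to a fixed negative power of $e^{\operatorname{Re}\tau}$. Add $e^{-\nu\tau}y$ to the coordinates of $\gamma(\tau)$ that are not involved in $D_0$, where $y$ lies in the unit polydisc. For large $\nu$, the implicit function theorem determines the other coordinates. This gives a holomorphic family $\gamma(\tau,y)\in Z_\delta$ over a half-strip, along which $S$ changes by $o(1)$.

By Lemma 3.6(3) and the Phragmén–Lindelöf principle in $\tau$, each Taylor coefficient of $f$ in $h$ vanishes on this family. The family covers an open subset of $Z$, so the coefficient vanishes on the whole component. The last assertion follows from Lemma 3.3. ∎

### 3.5. Elimination of the remaining variables

We recall the basic step of cylindrical decomposition [3, Theorem 5.16]. For a finite family of polynomials in one variable, there is a finite family of polynomials in their coefficients with the following property. Over any connected set on which the latter have constant signs, the real roots of the nonzero members are given by finitely many ordered continuous functions. Each member has constant sign on each of their graphs and on each band between them.

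**Proposition 3.10.** *Let $h^*\in(\mathfrak m^\flat)^l$, let $\mathcal F\subset\mathcal R_l(\mathcal D)$ be finite, and let $\delta,\nu$ be given. There is a connected set $C$ of real pairs $(b,h)$ with $b\in Z_\delta$ and $|h|<\Lambda^{-\nu}$, such that $(b^0,h^*)\in{}^*C$ and the elements of $\mathcal F$ have constant signs on $C$.*

*It contains a curve $(\gamma,h(\tau))$, where $\gamma$ is adapted and the $h_i(\tau)\in\mathcal H_1$ have positive valuation. Every element of $\mathcal R_l(\mathcal D)$ that vanishes at $(b^0,h^*)$ vanishes on this curve.*

*Proof.* We argue by induction on $l$. We may enlarge $\mathcal D$, decrease $\delta$ and increase $\nu$. Elements of $\mathcal F$ with zero series will vanish on $C$ by Lemma 3.9, so we discard them.

Let $l=0$. By Lemma 3.7, the remaining elements have no zeros on $Z_\delta$, and we take the set given by Lemma 3.3. An element that vanishes at $b^0$ has zero series, so it vanishes on the curve.

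Let $l\ge1$. We distinguish two cases.

- (a) Some element of $\mathcal R_l$ with nonzero series vanishes at $(b^0,h^*)$. We add it to $\mathcal F$.
- (b) There is no such element.

Write the elements of $\mathcal F$ as $x^\alpha uW$ by Lemma 3.7. Consider the family formed by the polynomials $W$ and $h_l\pm\Lambda^{-\nu}$.

In case (a), one of them, say $W_1$, vanishes at $(b^0,h^*)$. So $h^*_l$ is algebraic over the field generated by the values of $\mathcal R_{l-1}(\mathcal D)$. Let $W_0$ be its minimal polynomial, with denominators cleared and coefficients lifted to $\mathcal R_{l-1}(\mathcal D)$. We add $W_0$ to the family.

Apply the induction hypothesis to the functions given by cylindrical decomposition and, in case (a), to the leading coefficient of $W_0$. We obtain a connected set $C'$ and a curve in it. Let $C$ be the graph or band over $C'$ that contains $(b^0,h^*)$. It is connected and lies between $\pm\Lambda^{-\nu}$, and $\mathcal F$ has constant signs on it.

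Over the curve, the real roots of the distinguished polynomials belong to the real closed field $\mathcal H_1$ and have positive valuation. If $C$ is a graph, as it always is in case (a), we take for $h_l(\tau)$ the corresponding root. If $C$ is a band bounded by two, one or none of these roots, we take respectively their mean, the root plus or minus $\xi_1$, or $0$.

Finally let $g\in\mathcal R_l(\mathcal D)$ vanish at $(b^0,h^*)$. In case (b) its series is zero, so $g$ vanishes on the curve. In case (a), divide $g$ by $W_1$. Multiply the remainder by a power of the leading coefficient of $W_0$ and divide by $W_0$. The new remainder has smaller degree than $W_0$ and vanishes at $h_l^*$. Hence all its coefficients vanish at the given point, and by induction they vanish on the curve. Since $W_0$ and $W_1$ vanish there too, so does $g$. ∎

*Proof of Theorem 3.2.* (i) By Lemma 3.5 and (3.1), we can apply Proposition 3.10 with $h^*=h_P$ to the functions $f(\pi(b)+h)$. Take the images of $C$ and of the curve under $(b,h)\mapsto\pi(b)+h$. The strip field is $\mathcal H_1$, and its variable $S$ equals $T_1+o(1)$ on the curve.

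(ii) We have $\mathcal O^\flat\subset\mathcal O$ and $\mathfrak m\subset\mathfrak m^\flat$. We show by induction on $l$ that each $h\in(\mathfrak m^\flat)^l$ is congruent modulo $\mathfrak m$ to some $h^0$ such that all values of $\mathcal R_l$ at $(b^0,h^0)$ are zero or units of $\mathcal O$. Then $P^0=\pi(b^0)+h_P^0$ will do. For $l=0$ the claim follows from Lemmas 3.7 and 3.9, since the $x^\alpha$ are units of $\mathcal O$.

Let $l\ge1$, and suppose that $h^0=h$ does not work. By the same lemmas, after a linear change some distinguished polynomial $W$ has its value at $(b^0,h)$ in $\mathfrak m$. Replace $h'$ by the point given by the induction hypothesis. The value of $W$ remains in $\mathfrak m$. The values of $\mathcal R_{l-1}$ now generate a field $\mathbb K\subset\mathcal O$, and by convexity its real closure also lies in $\mathcal O$.

As $W$ is monic, $h_l$ is congruent modulo $\mathfrak m$ to one of its complex roots. The imaginary part of this root lies both in $\mathfrak m$ and in the real closure of $\mathbb K$, so it is zero. Take this root as $h_l^0$. Division by $W$ shows that all values of $\mathcal R_l$ lie in the field $\mathbb K(h_l^0)\subset\mathcal O$.

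It remains to treat $J=0$, where $\mathcal A=\mathbb R\{a\}$. The proofs of Proposition 3.10 and of (ii) apply without the variable $b$. One takes $\mathcal R_l=\mathbb R\{h\}$, $h=a$, $\Lambda=2$, $\mathcal H_1=\mathcal H_{\rm P}$ and $\xi_1=e^{-\tau}$, and lets $\mathfrak m^\flat$ be the infinitesimals. Lemmas 3.6 and 3.7 become the classical Weierstrass theorems, and a function with zero series is zero. ∎

## 4. The finiteness theorem

We now combine the reduction of Section 2 with Theorem 3.2.

**Theorem 4.1.** *Let $(X,g)$ be a closed real analytic Riemannian manifold, let $2\le n<\dim X$, and let $K>0$. The closed $n$-dimensional minimal immersions satisfying (0.1) lie in finitely many deformation classes. Their volumes form a finite set.*

*Proof.* Otherwise there is a sequence $F_k\in\mathcal M_K$ of pairwise inequivalent immersions. Proposition 2.3 gives functions $G_i\in\mathcal A_0$ and, along a subsequence, zeros $(a_k,T_k)$. These define a point $P$.

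Apply Theorem 3.2(i) to the functions $G_i$, $\delta^2-a_i^2$ and $T_j-1/\delta$. Infinitely many $(a_k,T_k)$ then lie in one connected component of the real analytic set $\{G=0\}$. Any two points of such a component are joined in it by a piecewise analytic arc [4]. By Proposition 2.3(1), the corresponding $F_k$ are deformation equivalent. This is a contradiction. ∎

The first consequence concerns the limit of a degenerating sequence.

**Corollary 4.2.** *If a sequence $F_k\in\mathcal M_K$ converges as varifolds to $V$, possibly with multiplicity, then $\operatorname{Vol}(F_k)$ equals the mass of $V$ for all large $k$. If $\mathcal M_K$ is infinite modulo reparametrization, then $X$ contains a nontrivial continuous family of closed minimal submanifolds.*

*Proof.* A convergent sequence in a finite set is eventually constant. For the second statement, two distinct elements must lie in the same class. ∎

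The second consequence concerns the hypersurfaces of bounded index, which are those produced by min-max theory.

**Corollary 4.3.** *Let $3\le\dim X\le7$. The closed connected embedded minimal hypersurfaces with volume at most $V_0$ and Morse index at most $I_0$ lie in finitely many deformation classes and have finitely many volumes.*

*Proof.* Buzano and Sharp [6] prove that, in these dimensions, $\int|\mathrm{II}|^n$ is bounded on this set by a constant depending only on $V_0$, $I_0$ and $(X,g)$. ∎

For surfaces, the total curvature is controlled by the area and the topology.

**Corollary 4.4.** *In any codimension, the closed immersed minimal surfaces with bounded area and with Euler characteristic bounded below lie in finitely many deformation classes and have finitely many areas. If $X$ has negative sectional curvature, for instance if it is hyperbolic, the bound on the area is not needed.*

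*Proof.* The Gauss equation and the Gauss–Bonnet formula give
$$\int_M|\mathrm{II}|^2=2\int_M\sec(TM)-4\pi\chi(M).$$
If $\sec\le-c<0$, this also gives $c\operatorname{Area}(F)\le-2\pi\chi(M)$. ∎

**Remark 4.5.** On $S^1\times S^n$, take the metric $dt^2+f(t)^2g_{S^n}$, where $f>0$ is smooth and has infinitely many critical values. The slices at the critical points are totally geodesic and have infinitely many volumes, all bounded. So Theorem 4.1 fails for smooth metrics.

The deformations in the theorem are through immersions. We do not assert that they preserve embeddedness or the bound (0.1).

## Appendix A. Packets as functions of two scales

*Proof of Lemma 1.2.* By composing with linear functionals we may assume that $f$ is scalar. Let $0<|x|\le\varrho_d$ and $H=|x|^{-\delta}$. For large $C_\delta$ we have $H\ge C_\delta^2(d+1)^2$ and $\log(1/|x|)\le H^{1/2}$.

The solutions $y\in\Omega_\delta$ of $e^{-y}=x$ are spaced by $2\pi$ on the segment $\operatorname{Re}y=\log(1/|x|)$, $|\operatorname{Im}y|<H$. At these points $f$ agrees with a unique polynomial $f^\sharp(x,\cdot)$ of degree at most $d$. By Lagrange's formula it is holomorphic in $x\neq0$.

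Let $A$ be its maximum modulus on the segment. Markov's inequality gives $A\le1+2\pi d^2A/H$, so $A\le2$. A polynomial of degree $d$ bounded by $A$ on $[-1,1]$ is bounded at $\zeta\in\mathbb C$ by
$$A\big(|\zeta|+\sqrt{1+|\zeta|^2}\big)^d\le Ae^{d|\zeta|},$$
by Bernstein's inequality. For $|y|\le H^{1/2}$, the normalized coordinate satisfies $|\zeta|\le2H^{-1/2}$. Hence $|f^\sharp(x,y)|\le4$.

So the singularity at $x=0$ is removable, and the maximum principle in $x$ gives the stated bound. The polynomial $f^\sharp(0,\cdot)$ is bounded, hence constant.

For small $\delta'$, every $T\in\Omega_{\delta'}$ satisfies $|T|\le|x|^{-\delta/4}$, where $x=e^{-T}$. If $|x|^{1/2}\le\varrho_d$, the Schwarz lemma with $\varrho=|x|^{1/2}$ gives (1.1). Otherwise (1.1) is trivial. ∎

## Appendix B. Gevrey expansion of a stepwise convergent series

*Proof of Lemma 3.5.* Each $e^{T_j}$ becomes $x^{-\alpha_j}e^{L_j+h_j}$, or the exponential of a component of $T^\flat$ times $e^{h_j}$. So it suffices to treat $f=\sum f_d\in\mathcal A_0$.

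Apply Lemma 1.2 successively to the $T_j$ that are not low. We obtain functions $f_d^\sharp(X,Y)$, which are packets in the other variables. After enlarging $C_\delta$, they satisfy
$$|f_d^\sharp|\le Cq^d\quad\text{for }|X|\le\varrho,\ \ |Y|\le\varrho^{-\delta/2},\ \ \varrho\le\varrho_d.$$

Consider the coefficient of $X^\beta Y^{\beta'}$. Letting $\varrho\to0$ in Cauchy's estimate shows that it vanishes if $\delta|\beta'|>2|\beta|$. Taking $\varrho=\varrho_d$ bounds it by $Cq^d\varrho_d^{-|\beta|}$. Its sum over $d$ is therefore stepwise convergent, on a domain independent of $\beta$ and $\beta'$.

Choose a basis $\xi$ in which the $x^{\alpha_j}$ are monomials. Substitute
$$X_j=x^{\alpha_j}e^{-L_j-h_j},\qquad Y_j=\pi_j(b)+h_j,$$
and shift the other variables by the corresponding components of $h$. This defines a series $\hat f$ with coefficients in $\mathcal A^\flat[S]$, all defined on one domain.

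We verify (∗). Given $b$ and $N$, let $d_1=\lceil C_1N\Lambda\rceil$, with $C_1$ large. Then $|Y|\le\varrho_{d_1}^{-\delta/2}$. Since $|e^{-L_j}|\le C\Lambda$, the condition $|\zeta|<(N\Lambda)^{-\nu}$ implies $|X|\le\varrho_{d_1}$ for large $\nu$. Define
$$f_N=\sum_{d\le d_1}f_d^\sharp+\sum_{d>d_1}\big(\text{Taylor polynomial of }f_d^\sharp\text{ of degree less than }N\text{ in }X\big).$$
It has the required Taylor coefficients. The first sum is bounded. The second is at most
$$CN\sum_{d>d_1}q^d(2d/d_1)^{2N/\delta}\le Cq^{d_1/2},$$
because $d_1\ge C_1N$.

At $\zeta=\xi$, the first sum equals $\sum_{d\le d_1}f_d$. Hence $|f-f_N|\le Cq^{d_1/2}$. As $d_1\ge C_1N|S|$ and $|\xi|\ge e^{-C|S|}$, this is at most $C|\xi|^N$. ∎
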